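\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}\newcommand{\cQ}{\mathcal Q}\newcommand{\cG}{\mathcal G}
\newcommand{\ba}{\boldsymbol a}\newcommand{\bh}{\boldsymbol h}
\newcommand{\bk}{\boldsymbol k}\newcommand{\bp}{\boldsymbol p}
\newcommand{\br}{\boldsymbol r}\newcommand{\bu}{\boldsymbol u}
\newcommand{\bw}{\boldsymbol w}\newcommand{\bx}{\boldsymbol x}
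\newcommand{\by}{\boldsymbol y}\newcommand{\bz}{\boldsymbol z}
\newcommand{\0}{\boldsymbol 0}\newcommand{\balpha}{\boldsymbol\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{An exact Khintchine theorem for\\ affine subspaces of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an arbitrary affine subspace of $\RR^n$ and an arbitrary approximating function $\psi$, we give a necessary and sufficient condition, valid at almost every point of the subspace, for the point to be simultaneously $\psi$-approximable. The condition is the divergence of a series which depends on the point. This dependence cannot be avoided, because the zero-one law fails on affine subspaces.

Under a regularity condition the dependence on the point disappears, and we obtain weighted and Hausdorff measure laws on every affine subspace. We also determine exactly which affine subspaces are of Khintchine type, settling the critical case left open by Huang.
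\end{abstract}

\section{Introduction}

Write $|\cdot|$ for the maximum norm and $\norm{\cdot}$ for the distance to the nearest integer point. By an \emph{approximating function} we mean a non-increasing function $\psi:\NN\to(0,\infty)$ which tends to zero, and we put
\[
W_n(\psi)=\{\bx\in\RR^n:\norm{q\bx}<\psi(q)\text{ for infinitely many }q\in\NN\}.
\]
(If $\psi$ had a positive limit, this set would be $\RR^n$ by Dirichlet's Theorem.) Khintchine's Theorem states that $W_n(\psi)$ is null or has full measure according as $\sum\psi(q)^n$ converges or diverges. We ask what takes the place of this theorem when $\bx$ is confined to a proper affine subspace.

Let $n=d+\ell$ with $d,\ell\geq1$. After a permutation of coordinates, any $d$-dimensional affine subspace of $\RR^n$ has the form
\begin{equation}\label{eq:L}
\cL=\{(\by,(1,\by)A):\by\in\RR^d\},\qquad A\in\RR^{(d+1)\times\ell}.
\end{equation}
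Lebesgue measure $\lambda_d$, Hausdorff measures and cubes are carried over from $\RR^d$ to $\cL$ by this parametrisation. The subspace is of \emph{Khintchine type for divergence} if $\cL\cap W_n(\psi)$ has full measure whenever $\sum\psi(q)^n=\infty$. It is of \emph{Khintchine type} if, in addition, $\cL\cap W_n(\psi)$ is null whenever the sum converges. Let $\omega(A)$ be the supremum of all $\omega$ for which $\norm{A\bk}<|\bk|^{-\omega}$ has infinitely many solutions $\bk\in\ZZ^\ell$. The closest earlier results are the following.

\begin{itemize}
\item \emph{Coordinate subspaces.} Following work of Ram\'irez \cite{Ram}, it was shown by Ram\'irez, Simmons and S\"uess \cite{RSS} that $\RR^d\times\{\balpha\}$ is of Khintchine type for divergence if $d\geq2$, or if $d=1$ and $\omega(A)<n$. This is the main theorem of the thesis \cite{Sue}, which also contains a partial Hausdorff measure analogue. Both works state the conjecture that every affine subspace is of Khintchine type for divergence. On a coordinate subspace the problem is one of non-monotonic approximation in $\RR^d$, to which \cite{Gal} and now \cite{KM} apply. No such reduction is available for a general subspace.

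\item \emph{General subspaces.} After partial results of Huang and Liu \cite{HL} and Alvey \cite{Alv}, Huang \cite{Hua} proved that $\cL$ is of Khintchine type if $\omega(A)<n$, and is not if $\omega(A)>n$. For $\omega(A)=n$, let $\omega'(A)$ be the supremum of all $\omega'$ for which $\norm{A\bk}<|\bk|^{-n}(\log|\bk|)^{-\omega'}$ has infinitely many solutions. Huang showed that the convergence statement holds if $\omega'(A)<-1$ and fails if $\omega'(A)>n$. He also proved Jarn\'ik type theorems under Diophantine conditions on $A$.

\item \emph{Non-degenerate manifolds.} These are all of Khintchine type \cite{Ber,BY,BD}, and the same is true with weights \cite{BDY}.
\end{itemize}

Even the full conjecture would leave the measure of $\cL\cap W_n(\psi)$ undetermined when $\sum\psi(q)^n$ converges, and rational subspaces show that this measure need not be zero. We determine the set $\cL\cap W_n(\psi)$, up to a null set, for every $\cL$ and every $\psi$.

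\section{The main results}

A \emph{form} will mean an affine function $F(\bx)=a_0+\ba\cdot\bx$ on $\RR^n$. We write $\nabla F=\ba$, and call $F$ an \emph{integer form} if $(a_0,\ba)\in\ZZ^{n+1}$. For $\bx\in\cL$, let $D_\psi(\bx,q)$ be the number of integer forms, the zero form included, such that
\[
|\nabla F|\leq\frac1{\psi(q)}\qquad\text{and}\qquad |F|\leq\frac1q\ \text{ on }\ \cL\cap B\big(\bx,\sqrt{\psi(q)}\big).
\]
Divide the integers into the blocks $\cB_j=\{q\in\NN:2^{-j}\leq\psi(q)<2^{1-j}\}$ and define
\[
S_\psi(\bx)=\sum_{j=1}^\infty\ \max_{q\in\cB_j}\ q\,\psi(q)^nD_\psi(\bx,q),
\]
where empty blocks contribute zero.

\begin{theorem}\label{thm:main}
Let $\cL$ be any affine subspace as in \eqref{eq:L} and let $\psi$ be any approximating function. Then, for almost every $\bx\in\cL$,
\[
\bx\in W_n(\psi)\quad\Longleftrightarrow\quad S_\psi(\bx)=\infty.
\]
\end{theorem}

Since $D_\psi\geq1$ and $\#\cB_j\leq\max\cB_j$, the $j$-th term of $S_\psi(\bx)$ is at least $2^{-n}\sum_{q\in\cB_j}\psi(q)^n$. Thus the contribution of the zero form alone gives the statement conjectured in \cite{RSS,Sue}.

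\begin{corollary}\label{cor:div}
Every affine subspace of positive dimension is of Khintchine type for divergence.
\end{corollary}

For functions which decay regularly the criterion becomes independent of $\bx$, and it extends to Hausdorff measures. A \emph{dimension function} is a continuous non-decreasing function $f:(0,\infty)\to(0,\infty)$ with $f(r)\to0$ as $r\to0$. Put
\[
N_\psi(q)=\#\{\bk\in\ZZ^\ell:|\bk|\leq1/\psi(q),\ \norm{A\bk}\leq1/q\}.
\]

\begin{theorem}\label{thm:jarnik}
Let $\cL$ be as in \eqref{eq:L}, let $\psi$ be an approximating function and let $f$ be a dimension function with $r^{-d}f(r)$ non-increasing. Suppose that $q^{d+\kappa}f(\psi(q)/q)$ is non-increasing for some $\kappa>0$. Then, for every cube $I\subset\cL$,
\[
\cH^f(I\cap W_n(\psi))=
\begin{dcases}
\cH^f(I)&\text{if }\ \sum_{q=1}^\infty q^d\psi(q)^\ell f\Big(\frac{\psi(q)}q\Big)N_\psi(q)=\infty,\\[1ex]
0&\text{if }\ \sum_{q=1}^\infty q^d\psi(q)^\ell f\Big(\frac{\psi(q)}q\Big)N_\psi(q)<\infty.
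\end{dcases}
\]
In particular, if $q^\kappa\psi(q)$ is non-increasing for some $\kappa>0$, then $\cL\cap W_n(\psi)$ is null or has full measure according as $\sum\psi(q)^nN_\psi(q)$ converges or diverges.
\end{theorem}

\begin{remark*}
One cannot allow $\kappa=0$. Take $\balpha\in\RR^\ell$ and $c>0$ with $\norm{q\balpha}\geq cq^{-1/\ell}$ for all $q$, and let $\cL=\RR^d\times\{\balpha\}$, $\psi(q)=cq^{-1/\ell}$ and $f(r)=r^{d\ell/(\ell+1)}$. Then $q^df(\psi(q)/q)$ is constant and the series diverges, but $\cL\cap W_n(\psi)$ is empty. A weighted version of the Lebesgue measure statement is contained in Theorem \ref{thm:convex}.
\end{remark*}

Next we classify the subspaces on which Khintchine's Theorem holds in its original form. We use the convention $1/0=\infty$.

\begin{theorem}\label{thm:type}
The subspace \eqref{eq:L} is of Khintchine type if and only if
\begin{equation}\label{eq:type}
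\sum_{\bk\in\ZZ^\ell\setminus\{\0\}}\frac1{|\bk|^n\,\norm{A\bk}}<\infty.
\end{equation}
If \eqref{eq:type} fails, then there is an approximating function $\psi$ with $\sum\psi(q)^n<\infty$ such that almost every point of $\cL$ lies in $W_n(\psi)$.
\end{theorem}

One would naturally hope for a single series, independent of $\bx$, which works for all $\psi$. Indeed, Diophantine exponents are constant almost everywhere on any connected analytic manifold \cite{Kle}. Our last result shows that there is no such series.

\begin{theorem}\label{thm:example}
Let $1\leq d<n$ and let $X\subseteq[0,1]$ be any measurable set. There are a subspace $\cL$ of the form \eqref{eq:L} and an approximating function $\psi$ such that, for almost every $\bx=(x_1,\dots,x_n)\in\cL$,
\[
\bx\in W_n(\psi)\quad\Longleftrightarrow\quad x_1\in X.
\]
\end{theorem}

\begin{remark*}
Several ingredients of the proofs have predecessors. Covering a line by means of Minkowski's Theorem is the first step of the ubiquity method \cite{BDV} as it is used in \cite{RSS}. Rational points are counted by duality in \cite{RSS,Hua,BY}. The passage to Hausdorff measures, by enlarging only the tangential error, follows \cite{BLVV,Sue}. A Khintchine series corrected by a lattice point count also appears in the work of Kim and Neckrasov \cite{KN} on twisted approximation.

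The ubiquity argument of \cite{RSS} has to discard the rational points of small denominator, and this is where the Diophantine condition is needed. In Proposition \ref{prop:div} we keep these points and use a covering argument instead, in the spirit of mean porosity \cite{KR}.
\end{remark*}

\section{Preliminary results}

A \emph{body} is a compact convex set with non-empty interior which is symmetric about $\0$. We write $h_K(\ba)=\max_{\bx\in K}\ba\cdot\bx$, so that $K^\circ=\{h_K\leq1\}$ is the polar body, and we write $P(K)$ for the number of integer points in $K$. Implied constants in this section depend only on the dimension and on any dilation factors involved.

If $K'\subseteq K$ are bodies, then $K$ is covered by $\ll\operatorname{vol}(K)/\operatorname{vol}(K')$ translates of $K'$. To see this, take a maximal family of disjoint translates of $\frac12K'$ centred in $K$. The following facts are also well known; the second is due to Gillet and Soul\'e \cite{GS}.

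\begin{lemma}\label{lem:gon}
For every body $K\subset\RR^N$ and every fixed $c>0$,
\[
P(cK)\asymp P(K),\qquad P(K)\asymp\lambda_N(K)P(K^\circ),\qquad\lambda_N(K)\lambda_N(K^\circ)\asymp1.
\]
\end{lemma}

\begin{proof}
Let $\mu_i$ and $\mu_i^\circ$ be the successive minima of $K$ and $K^\circ$. We have $P(K)\asymp\prod_i\max\{1,\mu_i^{-1}\}$. The lower bound comes from small integer combinations of vectors attaining the minima, and the upper bound is in \cite{Henk}. Minkowski's Second Theorem gives $\lambda_N(K)\prod_i\mu_i\asymp1$, and Mahler's transference theorem gives $\mu_i\mu^\circ_{N+1-i}\asymp1$; see \cite[Chapter VIII]{Cas}. All three claims follow.
\end{proof}

For a non-empty bounded set $X\subset\RR^n$ put $|F|_X=\sup_X|F|$. Given $Q>0$ and a body $C\subset\RR^n$, let
\[
D(X,Q,C)=\#\{\text{integer forms }F:\ |F|_X\leq1/Q,\ h_C(\nabla F)\leq1\}.
\]
This is the number of integer points of a body in $\RR^{n+1}$. It does not decrease when $X$ is made smaller.

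\begin{lemma}\label{lem:D}
Let $X=\bx_0+X_0$, where $X_0$ is compact, convex and symmetric about $\0$.
\begin{itemize}
\item[(i)] If $Q$, $C$ or $X_0$ is multiplied by a fixed positive constant, then $D(X,Q,C)$ changes by at most a bounded factor.
\item[(ii)] If $C'\subseteq C$ and $Q'\geq Q$, then $\lambda_n(C')D(X,Q',C')\ll\lambda_n(C)D(X,Q,C)$.
\item[(iii)] The number of $(q,\bp)\in\ZZ^{n+1}$ with $|q|\leq Q$ and $q\bx_0-\bp\in C+QX_0$ is
\[
\asymp Q\,\lambda_n(C+QX_0)\,D(X,Q,C).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $|F|_X=|F(\bx_0)|+h_{X_0}(\nabla F)$, part (i) follows from Lemma \ref{lem:gon}.

For (ii), cover $(C')^\circ$ by $\ll\lambda_n(C)/\lambda_n(C')$ translates of $C^\circ$. If two forms counted by $D(X,Q',C')$ have their gradients in the same translate, then their difference is counted by $D(X,Q/2,C/2)$. Now apply (i).

The conditions in (iii) define a body $K$ of volume $2Q\lambda_n(C+QX_0)$. Its support function at the coefficient vector of $F$ equals $Q|F|_X+h_C(\nabla F)$. Hence $P(K^\circ)\asymp D(X,Q,C)$, and Lemma \ref{lem:gon} gives the claim.
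\end{proof}

We draw two consequences, one for each half of the theory. Let $\cL_0$ be the linear subspace parallel to $\cL$, again identified with $\RR^d$ by the first $d$ coordinates, and let
\[
E(Q,C)=\{\bx\in\cL:q\bx\in\ZZ^n+C\text{ for some integer }q\in[Q/2,Q]\}.
\]

\begin{lemma}\label{lem:upper}
Let $I=\bx_0+I_0$ be a cube in $\cL$ with centre $\bx_0$, let $Q\geq1$, and suppose that $\cL_0\cap C\subseteq QI_0$. The number of $(q,\bp)\in\ZZ^{n+1}$ with $1\leq q\leq Q$ and $q\bx-\bp\in C$ for some $\bx\in I$ is
\[
\ll\frac{Q^{d+1}\lambda_d(I)\lambda_n(C)}{\lambda_d(\cL_0\cap C)}\,D(I,Q,C).
\]
Moreover, $\lambda_d(I\cap E(Q,C))\ll\lambda_d(I)\,Q\,\lambda_n(C)\,D(I,Q,C)$.
\end{lemma}

\begin{proof}
Each such pair satisfies $q\bx_0-\bp\in C+QI_0$. The cube $QI_0$ is covered by $\ll Q^d\lambda_d(I)/\lambda_d(\cL_0\cap C)$ translates of $\cL_0\cap C$, so $C+QI_0$ is covered by the same number of translates of $2C$. Lemma \ref{lem:D}(iii) gives the first bound. The second follows, because $\{\bx\in\cL:q\bx-\bp\in C\}$ lies in a translate of $\frac2q(\cL_0\cap C)$.
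\end{proof}

For $\bu\neq\0$ put $\delta_{\bu}(C)=\max\{t:t\bu\in C\}$.

\begin{lemma}\label{lem:dirichlet}
There is a constant $c_1=c_1(n)>0$ with the following property. Let $J=\bz+[0,r]\bu$ be a segment, let $\delta=\delta_{\bu}(C)$, and let $Q,T\geq1$ satisfy
\[
T\delta\leq r\qquad\text{and}\qquad TQ\,\lambda_n(C)\,D(J,Q,C)\geq c_1.
\]
Then for every $\bx\in J$ there is a non-zero $(q,\bp)\in\ZZ^{n+1}$ with $0\leq q\leq Q$ and $q\bx-\bp\in C+[-T\delta,T\delta]\bu$.
\end{lemma}

\begin{proof}
Let $X_0=[-T\delta/Q,T\delta/Q]\bu$. The segment $\bx+X_0$ lies in the concentric triple of $J$, so $D(\bx+X_0,Q,C)\gg D(J,Q,C)$. Measured in multiples of $\bu$, every chord of $C$ parallel to $\bu$ has length at most $2\delta$, and adding $QX_0$ lengthens it by $2T\delta$. Hence $\lambda_n(C+QX_0)\geq T\lambda_n(C)$. If $c_1$ is large, then Lemma \ref{lem:D}(iii) provides a non-zero solution, and by symmetry we may take $q\geq0$.
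\end{proof}

\section{Proof of Theorem \ref{thm:main}: The divergence case}

All our divergence results come from the following statement about lines.

\begin{proposition}\label{prop:div}
Let $\bx(y)=\bz+y\bu$, $y\in\RR$, be a line in $\RR^n$. Let $C_1\supseteq C_2\supseteq\cdots$ be bodies whose diameters tend to zero, and suppose that the numbers $\delta_j=\delta_{\bu}(C_j)$ satisfy $\delta_{j+1}\leq\gamma\delta_j$ for some fixed $\gamma<1$. Let $Q_j\in\NN$ and $r_j=\sqrt{\delta_j}$. For a bounded interval $J$ put
\[
\eps_j(J)=\max_{Q\in\{1,\dots,Q_j\}}Q\,\lambda_n(C_j)\,D(\bx(J),Q,C_j).
\]
Then almost every $y$ with $\sum_j\eps_j([y-r_j,y+r_j])=\infty$ lies in infinitely many of the sets
\[
E_j=\{y\in\RR:q\bx(y)\in\ZZ^n+4C_j\text{ for some integer }1\leq q\leq Q_j\}.
\]
\end{proposition}

\begin{proof}
Suppose not. Then there are an index $j_0$ and a bounded set $G$ of positive measure such that the series diverges on $G$, while $G\cap E_j=\emptyset$ for $j\geq j_0$. Increasing $j_0$, we may assume that $r_j\leq1$ and $C_j+[-r_j,r_j]\bu\subset(-1,1)^n$ for $j\geq j_0$. Only such $j$ are considered below, and $B(\xi,\rho)$ denotes the interval $[\xi-\rho,\xi+\rho]$. We will construct a family of intervals of infinite total length, and then show that its total length is finite.

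\medskip\noindent\emph{Step 1: a cover at each level.}
For each $j$, partition $\RR$ into half-open intervals $J$ of length $r_j$, and put
\[
T_J=\max\{1,c_1/\eps_j(J)\}.
\]
Call $J$ \emph{active} if $T_J\delta_j\leq r_j$. If $y\in J$, then $\eps_j([y-r_j,y+r_j])\leq\eps_j(J)$. If $J$ is not active, then $\eps_j(J)<c_1r_j$, and $\sum r_j<\infty$. Hence, for every $y\in G$, the sum of $1/T_J$ over the active intervals of all levels containing $y$ diverges. Integrating over $G$, we get
\begin{equation}\label{eq:infinite}
\sum_{J\text{ active}}\frac{\lambda_1(G\cap J)}{T_J}=\infty.
\end{equation}

Call $(\xi,q)\in\RR\times\NN$ a \emph{centre of level $j$} if $q\leq Q_j$ and $q\bx(\xi)\in\ZZ^n+C_j$. For an active interval $J$ of level $j$, let $\cG_J$ consist of all intervals
\[
B(\xi,T_J\delta_j/q),\qquad(\xi,q)\text{ a centre of level }j,
\]
which meet $G\cap J$. These intervals cover $G\cap J$. Indeed, for $y\in J$, Lemma \ref{lem:dirichlet} gives a non-zero $(q,\bp)$ with $0\leq q\leq Q_j$ and a number $|t|\leq T_J\delta_j$ such that $q\bx(y)-\bp-t\bu\in C_j$. The choice of $j_0$ rules out $q=0$, and so $(y-t/q,q)$ is a centre.

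The radii in $\cG_J$ take finitely many values. Therefore $G\cap J$ is still covered by the \emph{maximal} members of $\cG_J$, by which we mean those not contained in a member of larger radius. Selecting greedily in order of decreasing radius, we obtain finitely many pairwise disjoint maximal members whose concentric triples cover $G\cap J$.

To each selected interval $B(\xi,T_J\delta_j/q)$ we attach the \emph{hole} $B(\xi,\delta_j/q)$. Holes coming from different $J$ are regarded as different. The holes coming from $J$ have total length at least $\lambda_1(G\cap J)/(3T_J)$. By \eqref{eq:infinite}, the total length of all holes is infinite.

\medskip\noindent\emph{Step 2: overlaps between holes.}
Fix a hole $B=B(\xi,\rho)$ and a number $0<\sigma\leq\rho$. We claim that the number of holes which meet $B$ and have radius in $(\sigma/2,\sigma]$ is bounded in terms of $\gamma$ alone.

If $B$ has level $j$, then $B(\xi,3\rho)\subseteq E_j$, because $\delta_j\bu\in C_j$. So $B(\xi,3\rho)$ misses $G$. Let $B(\xi',\rho')$, with $\rho'=\delta_{j'}/q'$, be one of the holes to be counted, coming from an interval $J'$ of level $j'$. Then $|\xi'-\xi|\leq2\rho$, and $B(\xi',T_{J'}\rho')$ meets $G\cap J'$. It follows that
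\begin{equation}\label{eq:big}
\rho\leq T_{J'}\rho'\leq r_{j'}.
\end{equation}
Thus $J'$ meets $B(\xi,3r_{j'})$, which leaves at most seven choices of $J'$ for a given level $j'$. For a given $J'$, the selected intervals in question are disjoint, have radius at least $\rho$ and are centred in $B(\xi,2\rho)$, so there are at most three of them. Each level therefore contributes at most $21$ holes.

It remains to bound the number of levels. Let $B(\xi'',\rho'')$, with $\rho''=\delta_{j''}/q''$, be another of the holes to be counted, of level $j''>j'$. Then
\[
\frac{q''}{q'}=\frac{\delta_{j''}}{\delta_{j'}}\cdot\frac{\rho'}{\rho''}\leq2\gamma^{j''-j'}.
\]
Suppose that the right-hand side is at most $1/5$. Since $q''\leq q'\leq Q_{j'}$ and $C_{j''}\subseteq C_{j'}$, the pair $(\xi'',q'')$ is also a centre of level $j'$. By \eqref{eq:big},
\[
\frac{T_{J'}\delta_{j'}}{q''}\geq5T_{J'}\rho'\geq T_{J'}\rho'+4\rho\geq T_{J'}\rho'+|\xi'-\xi''|.
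\]
So $B(\xi'',T_{J'}\delta_{j'}/q'')$ contains $B(\xi',T_{J'}\rho')$. In particular it belongs to $\cG_{J'}$, and this contradicts maximality. Hence $j''-j'<\log10/\log(1/\gamma)$, which proves the claim.

\medskip\noindent\emph{Step 3: conclusion.}
Apply the claim with $\sigma=\rho,\rho/2,\rho/4,\dots$. It shows that the holes which meet $B$ and are no longer than $B$ have total length $\ll\lambda_1(B)$. From any finite family of holes we can select disjoint ones so that every hole in the family meets a selected hole which is at least as long. All holes lie within distance $2$ of the bounded set $G$, so the selected holes have bounded total length. The total length of the family is therefore bounded independently of the family. This contradicts Step 1.
\end{proof}

\begin{remark}\label{rem:distinct}
If the same $q$ witnesses $y\in E_j$ for infinitely many $j$, then $q\bx(y)\in\ZZ^n$. So for almost every $y$ in the proposition, infinitely many different denominators occur.
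\end{remark}

\begin{corollary}\label{cor:global}
Let $\bu\in\cL_0\setminus\{\0\}$ and let $C_j$, $Q_j$ be as in Proposition \ref{prop:div}. Suppose that $\sum_jQ_j\lambda_n(C_j)D(I,Q_j,C_j)=\infty$ for some cube $I\subset\cL$. Then for almost every $\bx\in\cL$ there are infinitely many $q\in\NN$ such that $q\leq Q_j$ and $q\bx\in\ZZ^n+4C_j$ for some $j$.
\end{corollary}

\begin{proof}
For fixed $\bx\in\cL$, all the segments $\bx+[-r_j,r_j]\bu$ lie in one dilate of $I$. By Lemma \ref{lem:D}(i), the series in Proposition \ref{prop:div} diverges at $\bx$. Now use Remark \ref{rem:distinct} and Fubini's Theorem.
\end{proof}

\begin{proof}[Proof of the divergence case of Theorem \ref{thm:main}]
Choose $\bu\in\cL_0$ with $|\bu|=1$. For large $j$ put
\[
\delta_j=2^{-j}/5,\qquad C_j=[-\delta_j,\delta_j]^n,\qquad Q_j=\max\{q:\psi(q)\geq2^{-j}\}.
\]
If $\bx\in\cL$ and $q\in\cB_j$, then $q\leq Q_j$, and the segment $X=\bx+[-r_j,r_j]\bu$ lies in $\cL\cap B(\bx,\sqrt{\psi(q)})$. By Lemma \ref{lem:D}(i),
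\[
q\,\psi(q)^nD_\psi(\bx,q)\ll q\,\lambda_n(C_j)\,D(X,q,C_j).
\]
So the series in Proposition \ref{prop:div} diverges wherever $S_\psi$ does. Apply the proposition to every line in $\cL$ parallel to $\bu$, and note that $4\delta_j<\psi(q)$ for $q\leq Q_j$. By Remark \ref{rem:distinct} and Fubini's Theorem, almost every $\bx\in\cL$ with $S_\psi(\bx)=\infty$ lies in $W_n(\psi)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: The convergence case}

Denote the $j$-th term of $S_\psi(\bx)$ by $S_j(\bx)$. Lemma \ref{lem:upper} treats one dyadic range of denominators at a time. A block $\cB_j$ may contain arbitrarily many such ranges, and the difficulty is to bound the sum of their contributions by the maximum $S_j$.

Fix a large $j$ with $\cB_j\neq\emptyset$. Implied constants will not depend on $j$. Put
\[
\delta=2^{1-j},\qquad C=[-\delta,\delta]^n,\qquad\rho=\rho_j=2^{-\lfloor j/(2n+2)\rfloor}.
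\]
Let $\cQ_j$ consist of the largest element of each non-empty set $\cB_j\cap[2^t,2^{t+1})$, $t\geq0$. Every $\bx\in\cL$ with $\norm{q\bx}<\psi(q)$ for some $q\in\cB_j$ lies in
\[
U_j=\bigcup_{Q\in\cQ_j}E(Q,C).
\]
For $0\leq i\leq n+1$, the half-open dyadic cubes in $\cL$ of side $\rho^i$ will be called the cubes of \emph{generation} $i$. Their sides are at least $2^{-j/2}$, so Lemma \ref{lem:upper} applies to them. Furthermore, if $I$ is such a cube, $\bx\in I$ and $Q\in\cB_j$, then $\cL\cap B(\bx,\sqrt{\psi(Q)})$ lies in the concentric cube $4I$. By Lemma \ref{lem:D}(i),
\begin{equation}\label{eq:compare}
Q\,\lambda_n(C)\,D(I,Q,C)\ll\inf_IS_j\qquad(Q\in\cB_j).
\end{equation}

Call an integer form \emph{small} for $(I,Q)$ if $Q|F|_I+h_C(\nabla F)<1$. There are $\asymp D(I,Q,C)$ small forms. Let $Y(I,Q)$ be their real span. This space grows as $I$ shrinks, and it shrinks as $Q$ grows. In particular, for fixed $I$ it takes at most $n+2$ values. We say that $(I,Q)$ is \emph{flat} if
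\[
|F|_I\leq c_2\,\delta\,|\nabla F|/Q\quad\text{for all }F\in Y(I,Q),\qquad\text{where }c_2=2n(d+1).
\]

\begin{lemma}\label{lem:flatsum}
For every cube $I$ of generation at most $n+1$,
\[
\sum_{\substack{Q\in\cQ_j\\(I,Q)\text{ flat}}}\lambda_d(I\cap E(Q,C))\ll\lambda_d(I)\inf_IS_j.
\]
\end{lemma}

\begin{proof}
Sort the numbers $Q$ in the sum into at most $n+2$ classes according to $Y(I,Q)$. Let $Q'$ be the largest member of a class and let $Q$ be any member. A small form for $(I,Q)$ belongs to $Y(I,Q')$ and satisfies $\delta|\nabla F|\leq h_C(\nabla F)<1$. As $(I,Q')$ is flat, we get $|F|_I\leq c_2/Q'$. Hence $D(I,Q,C)\ll D(I,Q',C)$. The members of the class add up to at most $4Q'$. The claim now follows from Lemma \ref{lem:upper} and \eqref{eq:compare}.
\end{proof}

\begin{lemma}\label{lem:flat}
There is a set $Z_j\subset\cL$, meeting each cube of generation $0$ in measure $\ll\rho_j$, with the following property. If $Q\in\cQ_j$ and $\bx\in E(Q,C)\setminus Z_j$, then $\bx$ lies in a cube $I$ of generation at most $n+1$ such that $(I,Q)$ is flat.
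\end{lemma}

\begin{proof}
Write $\nabla_{\cL}F\in\RR^d$ for the gradient of $\by\mapsto F(\by,(1,\by)A)$. Suppose that a linear space $Y$ of forms contains no non-zero form with $\nabla F=\0$, but contains a form with $\nabla_{\cL}F\neq\0$. Then we fix a non-zero $F_Y\in Y$ which maximises $|\nabla_{\cL}F|/|\nabla F|$, and put
\[
\Pi(Y,s)=\{\bx\in\cL:|F_Y(\bx)|\leq s\,|\nabla_{\cL}F_Y|\}.
\]
For all other spaces $Y$ put $\Pi(Y,s)=\emptyset$. Let $Z_j$ be the union of the sets $I\cap\Pi(Y(I,Q),\rho^{i+1})$ over $0\leq i\leq n$, over all cubes $I$ of generation $i$ and over all $Q\in\cQ_j$. Each of these sets has measure at most $2\rho\lambda_d(I)$, and each $I$ gives rise to at most $n+2$ different ones. This proves the measure bound.

Now let $\bx\in E(Q,C)\setminus Z_j$, say $q\bx-\bp\in C$ with $Q/2\leq q\leq Q$. Let $I_0\supseteq\dots\supseteq I_{n+1}$ be the cubes of generations $0,\dots,n+1$ which contain $\bx$. If $F$ is small for $(I_i,Q)$, then the integer
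\[
qF(\bp/q)=qF(\bx)-\nabla F\cdot(q\bx-\bp)
\]
has absolute value less than $1$. So every $F\in Y(I_i,Q)$ vanishes at $\bp/q$. It follows that $Y(I_i,Q)$ has dimension at most $n$, that it contains no non-zero form with $\nabla F=\0$, and that
\begin{equation}\label{eq:atx}
|F(\bx)|\leq2n\delta|\nabla F|/Q\qquad(F\in Y(I_i,Q)).
\end{equation}
The $n+2$ spaces $Y(I_i,Q)$ are nested, so $Y(I_i,Q)=Y(I_{i+1},Q)=Y$ for some $i\leq n$. We claim that
\begin{equation}\label{eq:slope}
\rho^{i+1}|\nabla_{\cL}F|\leq2n\delta|\nabla F|/Q\qquad(F\in Y).
\end{equation}
This is trivial if $\nabla_{\cL}$ vanishes on $Y$. Otherwise it holds for $F_Y$, by \eqref{eq:atx} and because $\bx\notin\Pi(Y,\rho^{i+1})$. It then holds on all of $Y$ by the choice of $F_Y$. Since $|F|_{I_{i+1}}\leq|F(\bx)|+d\rho^{i+1}|\nabla_{\cL}F|$, the bounds \eqref{eq:atx} and \eqref{eq:slope} show that $(I_{i+1},Q)$ is flat.
\end{proof}

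\begin{proof}[Proof of the convergence case of Theorem \ref{thm:main}]
Fix $M\in\NN$ and let $G=\{\bx\in\cL:|\bx|\leq M,\ S_\psi(\bx)\leq M\}$. For $N\in\NN$, let $G_N$ be the set of $\bx\in G$ such that $\lambda_d(I\cap G)\geq\lambda_d(I)/2$ for every dyadic cube $I\ni\bx$ of side at most $2^{-N}$. By the Lebesgue Density Theorem, the sets $G_N$ exhaust $G$ up to a null set. So it is enough to show that each $G_N\cap W_n(\psi)$ is null.

Every dyadic cube $I$ of side at most $1$ which meets $G_N$ satisfies $\lambda_d(I)\leq2^{Nd+1}\lambda_d(I\cap G)$. Let $I$ run over the cubes of generations $0,\dots,n+1$ which meet $G_N$. Lemmas \ref{lem:flatsum} and \ref{lem:flat} give
\[
\lambda_d\big((G_N\cap U_j)\setminus Z_j\big)\ll\sum_I\lambda_d(I)\inf_IS_j\ll_N\int_GS_j\,d\lambda_d.
\]
Summing over all large $j$, we obtain
\[
\sum_j\lambda_d(G_N\cap U_j)\ll_{M,N}\sum_j\rho_j+\int_GS_\psi\,d\lambda_d<\infty.
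\]
The blocks are finite, so every point of $\cL\cap W_n(\psi)$ lies in infinitely many $U_j$. The Borel--Cantelli Lemma completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:jarnik}: Weights and Hausdorff measures}

From now on, implied constants may depend on $A$ and on a fixed cube $I\subset\cL$. We begin with a Lebesgue measure statement for general convex targets.

\begin{theorem}\label{thm:convex}
Let $C_1\supseteq C_2\supseteq\cdots$ be bodies in $\RR^n$ whose diameters tend to zero. Put $g(q)=\lambda_n(C_q)D(I,q,C_q)$, and let $W$ be the set of $\bx\in\cL$ with $q\bx\in\ZZ^n+C_q$ for infinitely many $q\in\NN$.
\begin{itemize}
\item[(i)] If $\sum g(q)<\infty$, then $W$ is null.
\item[(ii)] If $\sum g(q)=\infty$, and $q^\kappa\delta_{\bu}(C_q)$ is non-increasing for some $\kappa>0$ and some $\bu\in\cL_0\setminus\{\0\}$, then $W$ has full measure in $\cL$.
\end{itemize}
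\end{theorem}

\begin{proof}
By Lemma \ref{lem:D}(i), the behaviour of the series does not depend on $I$. By Lemma \ref{lem:D}(ii), we have $g(q')\ll g(q)$ for $q'\geq q$. Hence
\begin{equation}\label{eq:cauchy}
\sum_qg(q)<\infty\quad\Longleftrightarrow\quad\sum_j2^jg(2^j)<\infty.
\end{equation}
The set $W$ is contained in $\limsup_jE(2^{j+1},C_{2^j})$, so (i) follows from Lemma \ref{lem:upper} and the Borel--Cantelli Lemma. For (ii), apply Corollary \ref{cor:global} to the bodies $\frac14C_{2^j}$, with $Q_j=2^j$ and $\gamma=2^{-\kappa}$.
\end{proof}

\begin{remark*}
For $C_q=\prod_i[-\psi_i(q),\psi_i(q)]$, with each $q^\kappa\psi_i(q)$ non-increasing, this is an exact weighted Khintchine theorem on $\cL$. In particular, the divergence of $\sum\psi_1(q)\cdots\psi_n(q)$ then implies full measure.
\end{remark*}

Let $A'$ be the matrix formed by the last $d$ rows of $A$. For $s,t>0$ consider the body
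\[
C(s,t)=\{(\bw,\bw A'+\bz):\bw\in\RR^d,\ \bz\in\RR^\ell,\ |\bw|\leq s,\ |\bz|\leq t\},
\]
which has volume $2^ns^dt^\ell$.

\begin{lemma}\label{lem:matrix}
For $0<s,t\leq1\leq Q$,
\[
D(I,Q,C(s,t))\asymp D(I,Q,[-t,t]^n)\asymp\#\{\bk\in\ZZ^\ell:|\bk|\leq1/t,\ \norm{A\bk}\leq1/Q\}.
\]
\end{lemma}

\begin{proof}
Write the coefficients of $F$ as $(\bh,\bk)\in\RR^{d+1}\times\RR^\ell$. On $\cL$ we have $F=(1,\by)(\bh+A\bk)$, so $|F|_I\asymp|\bh+A\bk|\geq|\nabla_{\cL}F|$. Also $h_{C(s,t)}(\nabla F)\asymp s|\nabla_{\cL}F|+t|\bk|$. Therefore
\[
Q|F|_I+h_{C(s,t)}(\nabla F)\asymp\max\{Q|\bh+A\bk|,\ t|\bk|\}.
\]
For each $\bk$ with $\norm{A\bk}\leq1/Q$ there are between $1$ and $3^{d+1}$ integer vectors $\bh$ with $|\bh+A\bk|\leq1/Q$. Finally, $[-t,t]^n$ lies between two fixed dilates of $C(t,t)$. Lemma \ref{lem:gon} now gives both estimates.
\end{proof}

We use the Mass Transference Principle of Beresnevich and Velani \cite{BV} in the following form. \emph{Let $f$ be a dimension function with $r^{-d}f(r)$ monotonic, and let $B(\by_k,r_k)$ be balls in $\RR^d$ with $r_k\to0$. If $\limsup_kB(\by_k,f(r_k)^{1/d})$ has full Lebesgue measure, then $\cH^f(B\cap\limsup_kB(\by_k,r_k))=\cH^f(B)$ for every ball $B$.}

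\begin{proof}[Proof of Theorem \ref{thm:jarnik}]
Choose $0<c<1$ such that $|(\bw,\bw A')|\leq1/4$ whenever $|\bw|\leq c$. Put
\[
\Psi(q)=c\,q\,f(\psi(q)/q)^{1/d},\qquad C_q=C(\Psi(q),\psi(q)/2).
\]
By hypothesis, $q^{\kappa/d}\Psi(q)$ is non-increasing. For any $\bu\in\cL_0\setminus\{\0\}$, the number $\delta_{\bu}(C_q)$ is a constant multiple of $\Psi(q)$. By Lemma \ref{lem:matrix}, the function $g$ of Theorem \ref{thm:convex} satisfies
\[
g(q)\asymp q^d\psi(q)^\ell f(\psi(q)/q)N_\psi(q)\qquad\text{for large }q.
\]

Suppose that $\sum g(q)<\infty$, and let $Q=2^j$ be large. Apply Lemma \ref{lem:upper} to the body $[-\psi(Q),\psi(Q)]^n$, with $2Q$ in place of $Q$. It shows that the points $\bx\in I$ with $\norm{q\bx}<\psi(q)$ for some $q\in[Q,2Q]$ are covered by $\ll Q^{d+1}\psi(Q)^\ell N_\psi(Q)$ sets of diameter at most $2\psi(Q)/Q$. Since $f(2r)\leq2^df(r)$, the values of $f$ at these diameters add up to $\ll Qg(Q)$. By \eqref{eq:cauchy}, $\cH^f(I\cap W_n(\psi))=0$.

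Now suppose that $\sum g(q)=\infty$. For $\bx=(\by,(1,\by)A)$ and $(\bp,\br)\in\ZZ^d\times\ZZ^\ell$ we have
\begin{equation}\label{eq:split}
q\bx-(\bp,\br)=(\bw,\bw A'+\bz),\qquad\text{where }\bw=q\by-\bp,\quad\bz=(q,\bp)A-\br.
\end{equation}
So, by Theorem \ref{thm:convex}(ii), almost every $\by\in\RR^d$ lies in infinitely many balls $B(\bp/q,\Psi(q)/q)$ with $\norm{(q,\bp)A}\leq\psi(q)/2$. We may restrict to $|\bp|\leq q^2$, so that each $q$ contributes finitely many balls. As $r^{-d}f(r)$ is non-increasing, $\Psi(q)/q\leq f(c\psi(q)/q)^{1/d}$. By the Mass Transference Principle, the $\limsup$ set of the corresponding balls $B(\bp/q,c\psi(q)/q)$ meets $I$ in a set of measure $\cH^f(I)$. If $\by$ lies in one of these balls, then \eqref{eq:split} gives $\norm{q\bx}\leq\frac34\psi(q)$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:type}: Subspaces of Khintchine type}

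Assume first that \eqref{eq:type} holds. A non-zero vector $\bk$ is counted by $N_\psi(q)$ only if $q\leq1/\norm{A\bk}$ and $\psi(q)\leq1/|\bk|$. Hence
\[
\sum_q\psi(q)^nN_\psi(q)\leq\sum_q\psi(q)^n+\sum_{\bk\neq\0}\frac1{|\bk|^n\norm{A\bk}}.
\]
If $\sum\psi(q)^n<\infty$, then $\cL\cap W_n(\psi)$ is null by Theorem \ref{thm:convex}(i) and Lemma \ref{lem:matrix}. Together with Corollary \ref{cor:div}, this shows that $\cL$ is of Khintchine type.

Now assume that \eqref{eq:type} fails. For $i\geq0$ let
\[
\eta_i=\min\{\norm{A\bk}:\bk\in\ZZ^\ell,\ 0<|\bk|\leq2^i\},\qquad b_i=\min\{1,2^{-ni}/\eta_i\}.
\]

\begin{lemma}
The series $\sum b_i$ diverges.
\end{lemma}

\begin{proof}
We may assume that every $\eta_i$ is positive. Let $0\leq h\leq i$. A cube of side $2^h$ contains at most one integer vector with $\norm{A\bk}<\eta_h/2$, as otherwise the difference of two such vectors would contradict the definition of $\eta_h$. So there are $\ll2^{\ell(i-h)}$ such vectors with $|\bk|\leq2^i$. Sort the vectors with $0<|\bk|\leq2^i$ according to the least $h$ for which $\norm{A\bk}\geq\eta_h/2$. The class belonging to $h$ has $\ll2^{\ell(i-h)}$ members. Since $n>\ell$,
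\[
\sum_{\bk\neq\0}\frac1{|\bk|^n\norm{A\bk}}\ll\sum_{i\geq0}2^{-ni}\sum_{h=0}^i\frac{2^{\ell(i-h)}}{\eta_h}\ll\sum_{h\geq0}\frac{2^{-nh}}{\eta_h}.
\]
Thus the last series diverges, and so does $\sum b_i$.
\end{proof}

Note that $b_0=1$, and put $M_i=\lceil(b_0+\dots+b_i)^{1/n}\rceil$. By the Abel--Dini Theorem,
\begin{equation}\label{eq:dini}
\sum_i\frac{b_i}{M_i^n}=\infty\qquad\text{and}\qquad\sum_i\frac{b_i}{M_i^{n+1}}<\infty.
\end{equation}
Define
\[
t_i=\frac{2^{-i}}{M_i},\qquad R_i=\frac{2^{ni}b_i}{M_i},\qquad Q_i=\lceil R_i\rceil,\qquad\psi(q)=\max\big(\{1/q\}\cup\{5t_i:Q_i\geq q\}\big).
\]
Then $\psi$ is an approximating function. As $n\geq2$, \eqref{eq:dini} gives
\[
\sum_q\psi(q)^n\ll1+\sum_i(R_i+1)t_i^n<\infty.
\]

Let $\bk$ attain the minimum $\eta_i$, and let $m$ be an integer with $0\leq m\leq M_i/2$. Then $|m\bk|\leq1/t_i$. Since $\eta_i\leq2^{-ni}/b_i$, we also have
\[
\norm{mA\bk}\leq\min\{1,1/(2R_i)\}\leq1/Q_i.
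\]
With $C_i=[-t_i,t_i]^n$, Lemma \ref{lem:matrix} yields
\[
Q_i\,\lambda_n(C_i)\,D(I,Q_i,C_i)\gg R_it_i^nM_i=b_i/M_i^n.
\]
By \eqref{eq:dini}, Corollary \ref{cor:global} applies with $\gamma=1/2$. As $4t_i<\psi(q)$ for $q\leq Q_i$, almost every point of $\cL$ lies in $W_n(\psi)$. \qed

\section{Proof of Theorem \ref{thm:example}: Failure of the zero-one law}

It is enough to treat $n=d+1$, since appending zero coordinates does not change $\norm{q\bx}$. We will construct a hyperplane $\cL=\{x_n=\alpha x_1+\beta\}$ which is crossed by rational hyperplanes at prescribed places and at prescribed small angles.

\medskip\noindent\emph{Step 1: the crossing points.}
For each $v\in\NN$, choose a non-empty finite union $X_v\subseteq[0,1]$ of closed intervals of positive length with $\lambda_1(X\triangle X_v)\leq2^{-v}$. Choose $0<\sigma<1$ such that the $\sigma$-neighbourhood $X_v^+$ of $X_v$ satisfies $\lambda_1(X_v^+\setminus X_v)\leq2^{-v}$. For a large integer $N$, put $\eps=1/(N\sqrt{\log N})$ and let $\xi$ run over $X_v\cap N^{-1}\ZZ$. As $N\to\infty$ we have $\sum_\xi\eps\to0$. On the other hand, comparison with the harmonic series gives $\sum_\xi\eps/(|y-\xi|+\eps)\gg_v\sqrt{\log N}$, uniformly for $y\in X_v$. Fix $N$ so large that
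\[
\sum_\xi\eps\leq2^{-v}\sigma\qquad\text{and}\qquad\sum_\xi\frac{\eps}{|y-\xi|+\eps}\geq1\quad(y\in X_v).
\]
List the triples $(\xi,\eps,\sigma)$ obtained for $v=1,2,\dots$ as a single sequence $(\xi_i,\eps_i,\sigma_i)_{i\geq1}$. By the Borel--Cantelli Lemma, almost every $y\in X$ lies in all but finitely many $X_v$, and almost every $y\in\RR\setminus X$ lies in only finitely many $X_v^+$. Hence:
\begin{itemize}
\item[(a)] $\sum_i\eps_i/\sigma_i\leq1$;
\item[(b)] $\sum_i\eps_i/(|y-\xi_i|+\eps_i)=\infty$ for almost every $y\in X$;
\item[(c)] for almost every $y\in\RR\setminus X$, we have $|y-\xi_i|\geq\sigma_i$ for all large $i$.
\end{itemize}

\medskip\noindent\emph{Step 2: the subspace and the function.}
Start with $K_0=[0,1]^2$, $\delta_0=1/2$ and $Q_0=0$. At stage $i$, pick a rational point $(a_i/k_i,b_i/k_i)$ in the interior of $K_{i-1}$ with $k_i$ prime. Note that $0<a_i<k_i$. For a number $\delta_i>0$, put
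\[
\eta_i=\delta_i^n/\eps_i,\qquad Q_i=\lceil k_i\delta_i^{1-n}\rceil,
\]
and let $K_i$ be the square of all $(\alpha,\beta)$ with
\[
|k_i\alpha-a_i-\eta_i|\leq\eps_i\eta_i,\qquad|k_i\beta-b_i+\xi_i\eta_i|\leq\eps_i\eta_i.
\]
We fix $\delta_i\leq\delta_{i-1}/2$ so small that $K_i\subseteq K_{i-1}$ and
\begin{equation}\label{eq:choice}
k_i\delta_i\leq\eps_i^2,\qquad\delta_i\log(3Q_i)\leq\eps_i,\qquad\eps_ik_i\delta_i^{1-n}\geq8(Q_{i-1}+1).
\end{equation}
The common point $(\alpha,\beta)$ of the squares $K_i$ defines $\cL$. Put $\psi(q)=\delta_i$ for $Q_{i-1}<q\leq Q_i$. The integer forms $F_i(\bx)=k_ix_n-a_ix_1-b_i$ satisfy $|\nabla F_i|=k_i$ and
\begin{equation}\label{eq:Fi}
|F_i(\bx)-\eta_i(x_1-\xi_i)|\leq\eps_i\eta_i(1+|x_1|)\qquad(\bx\in\cL).
\end{equation}

\medskip\noindent\emph{Step 3: points with $x_1\in X$.}
Let $\bx\in\cL$ with $x_1\in X$, and put $w_i=|x_1-\xi_i|+\eps_i$, so that $\eps_i\leq w_i\leq2$. Since $\sqrt{\delta_i}\leq\eps_i$, \eqref{eq:Fi} shows that $|F_i|\leq4\eta_iw_i$ on $\cL\cap B(\bx,\sqrt{\delta_i})$. By \eqref{eq:choice}, the integer
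\[
q=\Big\lfloor\frac{k_i\delta_i}{4\eta_iw_i}\Big\rfloor=\Big\lfloor\frac{\eps_ik_i\delta_i^{1-n}}{4w_i}\Big\rfloor
\]
lies in $(Q_{i-1},Q_i]$. All the forms $mF_i$ with $m\in\ZZ$ and $0\leq m\leq1/(k_i\delta_i)$ are counted by $D_\psi(\bx,q)$. Therefore
\[
q\,\psi(q)^nD_\psi(\bx,q)\geq\frac{\delta_i^n}{8\eta_iw_i}=\frac{\eps_i}{8w_i}.
\]
Different indices $i$ correspond to different blocks. By (b) and Theorem \ref{thm:main}, almost every $\bx\in\cL$ with $x_1\in X$ lies in $W_n(\psi)$.

\medskip\noindent\emph{Step 4: points with $x_1\notin X$.}
Fix a cube $I\subset\cL$. Let $V_i$ be the set of $\bx\in I$ such that $|x_1-\xi_i|\geq\sigma_i$ and $|q\bx-\bp|<\delta_i$ for some $(q,\bp)\in\ZZ^{n+1}$ with $1\leq q\leq Q_i$. For large $i$ and $\bx\in V_i$, it follows from (a) and \eqref{eq:Fi} that
\[
\eta_i\sigma_i/2\leq|F_i(\bx)|\ll\eta_i.
\]
The integer $qF_i(\bp/q)$ differs from $qF_i(\bx)$ by at most $2k_i\delta_i$. By \eqref{eq:choice}, both $Q_i\eta_i$ and $k_i\delta_i$ tend to zero, so this integer vanishes for large $i$. Consequently
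\[
q\leq\frac{4k_i\delta_i}{\eta_i\sigma_i}\qquad\text{and}\qquad a_ip_1\equiv-b_iq\pmod{k_i}.
\]
For each $q$ this leaves $\ll(q/k_i+1)q^{d-1}$ choices of $(p_1,\dots,p_d)$, and each choice accounts for measure at most $(2\delta_i/q)^d$. Summing over $q$ and using $n=d+1$, we find that
\[
\lambda_d(V_i)\ll\frac{\delta_i^{n}}{\eta_i\sigma_i}+\delta_i^d\log(3Q_i)\ll\frac{\eps_i}{\sigma_i}.
\]
By (a), almost every point of $I$ lies in only finitely many $V_i$. In view of (c), almost no $\bx\in I$ with $x_1\notin X$ lies in $W_n(\psi)$. \qed

\section{Future development}

Theorem \ref{thm:main} has no hypothesis other than the monotonicity of $\psi$, but Theorem \ref{thm:jarnik} is less complete. For $\psi(q)=q^{-\tau}$ and $f(r)=r^s$ it covers the range $d/(\tau+1)<s\leq d$. We have seen that its conclusion can fail at the lower endpoint, and we do not give a criterion for the Hausdorff measure outside this range. Two further problems which we have not treated are the inhomogeneous version of Theorem \ref{thm:main}, and whether condition \eqref{eq:type} forces the non-degenerate submanifolds of $\cL$ to be of Khintchine type.

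\end{document}
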